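\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lettertheorem}{Theorem}
\renewcommand{\thelettertheorem}{\Alph{lettertheorem}}
\newtheorem{lettercorollary}[lettertheorem]{Corollary}
\numberwithin{equation}{subsection}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ES}{ES}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Iw}{Iw}
\DeclareMathOperator{\Fil}{Fil}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
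\newcommand{\C}{\mathbf C}
\newcommand{\A}{\mathbf A}
\newcommand{\F}{\mathbf F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\sE}{\mathscr E}
\newcommand{\Oh}{\widehat{\mathscr O}}
\newcommand{\m}{\mathfrak m}
\newcommand{\bx}{\mathbf x}
\newcommand{\cyc}{\chi_{\mathrm{cyc}}}
\newcommand{\hot}{\mathbin{\hat\otimes}}

\begin{document}

\title{Klingen--Eisenstein classes and triple products without self-duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the rank zero case of the equivariant Birch--Swinnerton-Dyer conjecture for a non-CM elliptic curve over $\Q$ twisted by $\rho_1\otimes\rho_2$, where $\rho_1,\rho_2$ are odd irreducible two-dimensional Artin representations with $\det\rho_1\det\rho_2\neq1$. If the central $L$-value is non-zero, then the corresponding part of the Mordell--Weil group is finite, and so is that of the $p$-primary Tate--Shafarevich group for a set of primes $p$ of positive density. The main step is an explicit reciprocity law for Eisenstein classes on Siegel threefolds.
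\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}

Let $E/\Q$ be an elliptic curve and $\rho$ an Artin representation of $G_\Q$. The conjectures of Birch--Swinnerton-Dyer and Bloch--Kato predict that
\begin{equation}\label{eq:goal}
L(E,\rho,1)\neq0\quad\Longrightarrow\quad H^1_{\mathrm f}(\Q,V_pE\otimes\rho)=0 .
\end{equation}
Kato \cite{Kato04} proved this when $\rho$ has dimension one. For odd irreducible $\rho$ of dimension two, Bertolini, Darmon and Rotger \cite{BDR} proved its consequence for Mordell--Weil groups, and Kings, Loeffler and Zerbes \cite{KLZ} proved \eqref{eq:goal} for suitable ordinary primes. Both proofs use Beilinson--Flach classes.

The next case is a tensor product $\rho=\rho_1\otimes\rho_2$ of two such representations. Here Darmon and Rotger \cite{DR} proved the Mordell--Weil statement when $\det\rho_1\det\rho_2=1$ and the conductors of the $\rho_i$ are prime to that of $E$. Their classes come from diagonal cycles, which only see self-dual triple products. Twisting by any Dirichlet character of order greater than two destroys the determinant condition.

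In this paper we treat the tensor products for which that condition fails. In place of diagonal cycles we use the restriction of an Eisenstein class from a Siegel threefold to a product of two modular curves.

\subsection{Statements of the main results}

Let $E/\Q$ be an elliptic curve without complex multiplication. Let $\rho_1,\rho_2$ be odd irreducible two-dimensional Artin representations of $G_\Q$ with
\[ \det\rho_1\cdot\det\rho_2\neq1 . \]
Put $\rho=\rho_1\otimes\rho_2$, and let $F$ be the splitting field of $\rho_1\oplus\rho_2$. We allow $\rho$ to be reducible, and we impose no condition on conductors.

\begin{definition}
A prime $p$ is \emph{admissible} if:
\begin{enumerate}
\item $p\ge19$, $p\nmid N_E\cdot\operatorname{disc}(F)\cdot[F:\Q]$, and $\Gal(F(E[p^\infty])/F)=\GL_2(\Z_p)$;
\item $E$ is ordinary at $p$;
\item neither $\rho_1(\Fr_p)$ nor $\rho_2(\Fr_p)$ is scalar, and $(\det\rho_1\det\rho_2)(\Fr_p)\ne1$.
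\end{enumerate}
\end{definition}

By theorems of Serre, (1) and (2) hold for a set of primes of density one. Condition (3) asks that $\Fr_p$ avoid three subgroups of $\Gal(F/\Q)$, of indices at least $4$, $4$ and $2$. These cannot cover the group, so the admissible primes have positive density. In the statements below we fix any isomorphism $\C\cong\overline\Q_p$.

\begin{lettertheorem}\label{thmA}
Let $p$ be admissible. There are four classes in $H^1(\Q,V_pE\otimes\rho^\vee)$ whose images under the dual exponential map at $p$ are $L(E,\rho^\vee,1)$ times the members of a basis of $\Fil^0\mathbf D_{\mathrm{dR}}(V_pE\otimes\rho^\vee)$.
\end{lettertheorem}

Theorem \ref{thm:recip} gives a precise formula in terms of periods in coherent cohomology. Our main result is the following.

\begin{lettertheorem}\label{thmB}
Suppose that $L(E,\rho,1)\ne0$. Then $H^1_{\mathrm f}(\Q,V_pE\otimes\rho)$ and $H^1_{\mathrm f}(\Q,V_pE\otimes\rho^\vee)$ vanish for every admissible $p$. In particular
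\[ \Hom_{\Gal(F/\Q)}(\rho,E(F)\otimes\C)=0, \]
and for every admissible $p$ the $\rho$-part of the $p$-primary Tate--Shafarevich group of $E/F$ is finite.
\end{lettertheorem}

\begin{lettercorollary}\label{corC}
Let $k$ be a quartic field with Galois group $A_4$, or a quintic field with Galois group $A_5$, which is not totally real. Let $\chi$ be a Dirichlet character modulo $n$ with $\chi^2\ne1$. If $L(E/k,\chi,1)\neq0$, then the $\chi$-eigenspace of $\Gal(k(\mu_n)/k)$ on $E(k(\mu_n))\otimes\C$ is zero.
\end{lettercorollary}

Our method does not apply to self-dual triple products, and it gives no information on Tate--Shafarevich groups at primes which are not admissible.

\subsection{Outline of the proofs}

Put $\eta=(\det\rho_1\det\rho_2)^{-1}$. The Klingen Eisenstein series on $\GSp_4$ attached to $E$ and $\eta$ has the same weight as an abelian surface. It defines a class $\sE$ in the coherent cohomology $H^2(X,\omega)$ of a Siegel threefold. The period of $\sE$ against the weight one forms of $\rho_1$ and $\rho_2$ is the $L$-value (\S\ref{sec:coh}).

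This weight does not occur in \'etale cohomology with algebraic coefficients, so we use a sheaf $\cC$ of continuous functions. In \S\ref{sec:hida} we show that the relevant generalised eigenspace in $H^3(\cC)$ is a direct sum of copies of $H^1(E)$. The point is that a congruence with cusp forms would give a class in an adjoint Selmer group which is known to vanish. In \S\ref{sec:recip} we construct an explicit class $\xi$ from the Hodge--Tate period map, and show that the \'etale periods of $\xi\cup\sE$ are $\log\cyc$ times the coherent periods of $\sE$. Theorem \ref{thmA} follows. We do not need $p$-adic $L$-functions or syntomic regulators.

Theorem \ref{thmA} forces Selmer classes to be locally trivial at $p$. In \S\ref{sec:selmer} we eliminate these classes too. We do not construct an Euler system: a derived Hecke operator takes the place of Kolyvagin's derivative.

\subsubsection*{Comparison with earlier work}
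Extensions of Galois representations coming from Eisenstein cohomology go back to Harder. Sangiovanni Vincentelli and Skinner introduced the restriction of Siegel Eisenstein classes to a product of modular curves as a source of Euler systems. For \emph{cuspidal} representations of $\GSp_4$, the periods considered here were related to Galois cohomology by Loeffler and Zerbes \cite{LZ}, using syntomic methods. A reciprocity law at critical points for Rankin convolutions with theta series is proved in \cite{BS}.

The zeta integral in \S\ref{sec:coh} is a form of the $\mathrm{SO}_4\times\GL_2$ integral of Gelbart and Piatetski-Shapiro \cite{GPS}. The computation in \S\ref{sec:recip} is modelled on the identification of the Sen operator with a Cousin map, due to Pan \cite{Pan} for modular curves and to Boxer, Calegari, Gee and Pilloni \cite{BCGP} for Siegel threefolds. The operator in \S\ref{sec:selmer} is that of Harris and Venkatesh \cite{HV}, and the fixed-point argument there follows Venkatesh \cite{Ven}.

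\section{Setup and notation}

\subsection{Coefficients}

Fix an admissible $p$, and let $S$ be the set of primes dividing $pN_E\operatorname{disc}(F)$. Let $L\subset\overline\Q_p\cong\C$ be a finite extension of $\Q_p$, with integers $\cO$ and uniformiser $\varpi$. We enlarge $L$ freely. In particular $G_L$ acts trivially on the $\rho_i$. Put $V_E=V_pE\otimes L$ and $H^1(E)=V_E^\vee$.

Let $\alpha,\beta$ be the roots of $X^2-a_p(E)X+p$, with $\alpha$ the unit. Since $|\alpha|_\C=\sqrt p$,
\begin{equation}\label{eq:alpha}
\text{neither $\alpha$ nor $\beta$ is a root of unity times a rational power of $p$.}
\end{equation}
Let $\pi,\sigma_1,\sigma_2$ be the unitary cuspidal representations of $\GL_2(\A)$ attached to $E,\rho_1,\rho_2$. The last two exist by \cite{KW}. Artin representations are normalised by arithmetic Frobenius $\Fr_\ell$. The character $\eta$ is even, and $\rho\otimes\eta\cong\rho^\vee$.

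Fix a non-zero $G_L$-equivariant $L$-linear map $\mathrm{ht}:V_E\to\C_p$. For $c\in H^1(\Q_p,V_E\otimes\rho^\vee)$ define $\exp^*c\in\rho^\vee$ by
\[ \mathrm{ht}(c)=\exp^*c\cdot\log\cyc\quad\text{in }H^1(L,\C_p\otimes_L\rho^\vee). \]
This is the dual exponential map \cite[Ch.~II, \S1]{Kato93}. It identifies $H^1/H^1_{\mathrm f}$ with $\rho^\vee$, functorially in $\rho$.

\subsection{Shimura varieties}

Let $V=\Q^4$ be the symplectic space with $\langle e_1,e_4\rangle=\langle e_2,e_3\rangle=1$, the orthogonal sum of $V_1=\Q e_1+\Q e_4$ and $V_2=\Q e_2+\Q e_3$. Put
\[ G=\GSp(V),\qquad H=\GL(V_1)\times_{\det}\GL(V_2)\subset G . \]
Let $\nu$ be the similitude character, $B\subset G$ the upper triangular subgroup, $N$ its unipotent radical, and $Q$ the stabiliser of the line $\Q e_1$. Put $B_H=B\cap H$ and $N_H=N\cap H$. Let $\Iw\subset G(\Z_p)$ be the Iwahori subgroup.

Let $K=K^pK_p$, where $K_p$ consists of the elements of $G(\Z_p)$ which are upper triangular modulo $p^2$, and $K^p$ is maximal outside $S$ and sufficiently small. Let $Y$ be the Siegel threefold of level $K$ and $X$ a smooth toroidal compactification. We write $Y_1\subset X_1$ for modular curves, $Y_H$ for Shimura varieties of $H$, and $\iota:Y_H\to Y$ for the natural maps. A bar denotes base change to $\overline\Q$.

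Level structures are isomorphisms from $V\otimes\A_f$ to the rational Tate module. The group $G(\A_f)$ acts on them by composition, and on cohomology by pullback. Thus the sheaf attached to $V$ is the Tate module. By the congruence relation \cite[VII.4]{FC}, geometric Frobenius at $\ell\notin S$ satisfies the \emph{Hecke polynomial}. On a representation $\Pi$, its roots are $\ell^{3/2}$ times the spin Satake parameters of $\Pi^\vee$.

For $p$-adic Hodge theory we work on the pro-Kummer-\'etale site of $X_L$ \cite{DLLZ}. At infinite level at $p$ there is the Hodge--Tate map $h:V\otimes\Oh\to\hat\omega_{A^\vee}$, where $A$ is the universal semi-abelian surface. Its kernel is a Lagrangian, which defines the period map $\pi_{\mathrm{HT}}$; see \cite{Sch15} and \cite[\S4.4]{BP}. Put $\omega=\det\omega_{A^\vee}$, and write $h$ also for the map $\bigwedge^2V\otimes\Oh\to\hat\omega$. Quasi-isogenies make $\omega$ and $h$ equivariant for $G(\A_f)$. We use the same notation on modular curves.

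\subsection{Coefficient sheaves and Hecke operators}

By a \emph{flag} we mean a pair $(v,u)$ with $0\neq v\in V_{\Q_p}$ and $0\ne u\in v\wedge v^\perp$. Let $\mathfrak B$ be the set of flags which are congruent to $(e_1,e_1\wedge e_2)$ modulo $p^2$ after rescaling $v$ and $u$. Let $\cC_{k_1,k_2}$ be the module of continuous functions $\mathfrak B\to L$ which are homogeneous of degree $k_1-k_2$ in $v$ and of degree $k_2$ in $u$, and integral on primitive flags. We put
\[ \cC=\cC_{-1,-1}. \]
For $t=\diag(t_1,\dots,t_4)$ equal to $\diag(p,p,1,1)$ or $\diag(p^2,p,p,1)$, the operator $t_1^{k_1}t_2^{k_2}\sum_n nt$ acts on $H^*(Y,\cC_{k_1,k_2})$. Here $n$ runs over $N(\Z_p)/tN(\Z_p)t^{-1}$. We call these operators $U_1$ and $U_2$. They act on $H^2(X,\omega)$ by the same formula, with $k_1=k_2=-1$. Let $\mathbf T$ be the $\cO$-algebra generated by $U_1$, $U_2$ and the spherical operators outside $S$.

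For $i=1,2$ let $\mathfrak b_i$ be the set of non-zero vectors in $V_{i,\Q_p}$ which are congruent to $e_i$ modulo $p$ after rescaling. Let $\cD_i$ be the $\cO$-dual of the module of continuous integral functions on $\mathfrak b_i$ of degree $-1$. It defines a sheaf on modular curves of Iwahori level at $p$.

\subsection{Classes attached to weight one forms}

Let $\cU_i\subset X_{1,L}$ be the open set on which $h$ has no zero on $\mathfrak b_i$. At level $\Gamma_1(N_i)\cap\Gamma_0(p)$, where $N_i$ is the conductor of $\rho_i$, it is the complement of the closure of the multiplicative ordinary locus. In particular it is connected. Integrating the function $1/h$, and then applying the edge map for the projection to the \'etale site, gives a map
\[ \ES:H^1_c(Y_{1,L},\cD_i(1))\longrightarrow H^0(\cU_i,\Omega^1\otimes\omega^{-1}). \]
It commutes with $\GL_2(\A_f^p)$ and with the double coset operator $U_p'$ of $\diag(1,p)$. Global sections of $\Omega^1\otimes\omega^{-1}$ are cusp forms of weight one.

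\begin{lemma}\label{lem:ohta}
Let $a$ be an eigenvalue of $\rho_i(\Fr_p)$. There is a Hecke eigenclass $\mu\in H^1_c(Y_{1,\Z[1/S]},\cD_i(1)\otimes\rho_i^\vee)$ such that
\[ \ES(\mu(w))=y(w)\,g\qquad(w\in\rho_i). \]
Here $g\in\sigma_i\otimes|\det|^{1/2}$ is a non-zero Iwahori-fixed eigenvector of $U'_p$ which is new away from $p$, and $y\in\rho_i^\vee$ is a non-zero linear form vanishing on the other eigenspace of $\Fr_p$.
\end{lemma}

\begin{proof}
Let $\mathbf g$ be the Hida family through the $a$-stabilisation of the newform of $\rho_i$. It is non-Eisenstein and $p$-distinguished. By Shapiro's lemma, the $\mathbf g$-part of $H^1_c(\overline Y_1,\cD_i(1))$ is the weight one fibre of the module $M(\mathbf g)^*$ of \cite[\S7.2]{KLZ}. By the theorem of Wiles recalled there, this module and its unramified quotient $\mathscr F^-$ are free of ranks $2$ and $1$ over the Hecke algebra, which is Gorenstein. So the eigenspace of our form in the weight one fibre is a copy of $\rho_i$. It surjects onto the eigenspace in the fibre of $\mathscr F^-$, a line on which $\Fr_p$ acts by $a$. Since $H^0_c$ vanishes, this copy of $\rho_i$ defines a class $\mu$ over $\Z[1/S]$.

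Ohta \cite{Ohta} identifies $\mathscr F^-\hot\cO_{\C_p}$ with the $\mathbf g$-part of the $\Lambda$-adic cusp forms. Our line therefore corresponds to the $a$-stabilised newform. We compare his map with $\ES$. A class in $M(\mathbf g)^*$ gives Hodge--Tate differentials $\omega_r$ on $X_1(N_ip^r)$. At a character $\kappa$ modulo $p^r$, its $\Lambda$-adic form is the $\kappa$-weighted sum of the diamond translates of $U_p^rW_{N_ip^r}^{-1}\omega_r$, as in \cite[\S7.4]{KLZ}.

On the Tate curve at the cusp $0$ we have $h(v)=d(v)\,dt/t$, where $d(v)\in\Z_p^\times$ is the image of the primitive vector $v\in\mathfrak b_i$ in the \'etale quotient. The trace maps of the tower at this cusp are given by $U_p$ and sums of diamond operators. So integrating $\kappa\circ d$ and applying the edge map gives Ohta's expression, up to a unit of the Hecke algebra independent of $\kappa$. Both expressions are bounded measures on $\Z_p^\times$, so they also agree for $\kappa(d)=d^{-1}$. Hence $\ES(\mu(w))$ has the $q$-expansion of $y(w)g$, where $g$ is the Atkin--Lehner transform of the stabilised newform. Since $\cU_i$ is connected, the lemma follows.
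\end{proof}

A \emph{weight one datum} $(\mu_i,g_i,y_i)$ is obtained by applying to this $\mu$ and $g$ an element of the group algebra of $\prod_{\ell\in S,\,\ell\ne p}\GL_2(\Q_\ell)$. As $a$ varies, the two forms $y_i$ are a basis of $\rho_i^\vee$.

\subsection{Coherent and \'etale periods}

Let $J\subset H(\A_f)$ be a small enough level. For a class $e$ in the direct limit of the groups $H^2(X,\omega)$, and cusp forms $g_1,g_2$ of weight one, put
\[ \cP(e,g_1,g_2)=\vol(J)\tr(\iota^*e\cup g_1\cup g_2), \]
using the Serre trace on a compactification of $Y_H(J)$.

Put $j(v_1,v_2)=(v_1,v_1\wedge v_2)$. We call $\gamma\in G(\A_f)$ \emph{adapted} if $\gamma_p^{-1}j(\mathfrak b_1\times\mathfrak b_2)\subset\mathfrak B$. In that case $(\gamma\phi)\circ j$ has bidegree $(-1,-1)$ for $\phi\in\cC$, so it can be paired with $\cD_1\hot\cD_2$. Let $k$ be $\Z[1/S]$ or $L$, and let $R,R_1,R_2$ be Galois modules. For $x\in H^3(Y_k,\cC\hot R)$ and $\mu_i\in H^1_c(Y_{1,k},\cD_i(1)\otimes R_i)$ we obtain
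\[ [x;\gamma,\mu_1,\mu_2]=\vol(J)\tr\bigl(\iota^*(\gamma x)\cup\mu_1\cup\mu_2\bigr)\in H^1(k,R\otimes R_1\otimes R_2)[1/p]. \]
Neither pairing depends on $J$. For fixed $\gamma,\mu_1,\mu_2$, a fixed multiple of the second one is defined integrally and modulo every $\varpi^n$. Note that $\gamma\gamma'$ is again adapted if $\gamma'$ lies in $K$, or is one of the coset representatives defining an operator of $\mathbf T$.

\section{Klingen--Eisenstein classes in coherent cohomology}\label{sec:coh}

\subsection{Definition}

Write the Levi subgroup of $Q$ as $\{\diag(t,A,\det A/t)\}$ with $A\in\GL_2$. Let $I(s)$ be the representation of $G(\A)$ unitarily induced from $\eta(t)|t^2/\det A|^{s}\pi(A)$, and put $I=I(0)$. Eisenstein series are holomorphic on the unitary axis, so they give a map from $I$ to automorphic forms.

We label representations of $\mathrm U(2)\subset G(\mathbf R)$ so that sections of $\omega$ have weight $(1,1)$. Then $\omega$-valued forms of types $(0,2)$ and $(0,3)$ correspond to the $\mathrm U(2)$-types $(0,-2)$ and $(-2,-2)$. Since $\eta_\infty=1$ and $\pi_\infty$ has weights $\pm2,\pm4,\dots$, Frobenius reciprocity shows that each of these types occurs once in $I_\infty$.

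The second type is spanned by Klingen's antiholomorphic section of weight two. This section is killed by $\mathfrak p^+$, so by unitarity it is orthogonal to $\mathfrak p^-I_\infty$. The $(0,2)$-form defined by the first type is therefore $\bar\partial$-closed. Forms of moderate growth compute the cohomology of $\omega$ on $X$, and Serre duality against cusp forms is given by integration \cite[\S\S2--3]{Harris}. We thus get a $G(\A_f)$-equivariant map
\[ I_f\otimes|\nu|^{-1}\longrightarrow\varinjlim H^2(X,\omega),\qquad\Phi\longmapsto\sE_\Phi . \]
The twist appears because $\omega$ has the central character of $\bigwedge^2V$.

\subsection{Relation to the $L$-value}

\begin{proposition}\label{prop:period}
There are a constant $C\ne0$ and non-zero $H(\Q_\ell)$-invariant trilinear forms $Z_\ell$ on $I_\ell\otimes\sigma_{1,\ell}\otimes\sigma_{2,\ell}$, for $\ell\in S$, such that for factorisable data unramified outside $S$,
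\[ \cP(\sE_\Phi,g_1,g_2)=C\cdot L(E,\rho^\vee,1)\prod_{\ell\in S}Z_\ell(\Phi_\ell,g_{1,\ell},g_{2,\ell}). \]
\end{proposition}

\begin{proof}
Up to a constant, the left side is the value at $s=0$ of the integral of the Eisenstein series against $g_1\otimes g_2$ over $\A^\times H(\Q)\backslash H(\A)$. We unfold this for $\operatorname{Re}s\gg0$.

The group $H(\Q)$ has three orbits on $\mathbf P(V)$. The orbits $\mathbf P(V_1)$ and $\mathbf P(V_2)$ contribute zero by cuspidality. Let $\delta$ be the element of the Siegel Levi subgroup of $\mathrm{Sp}_4$ which sends $e_1+e_2$ to $e_1$ and fixes $e_2$. The stabiliser in $H$ of the line through $e_1+e_2$ consists of the pairs
\[ \left(\begin{pmatrix}a&x_1\\&d\end{pmatrix},\begin{pmatrix}a&x_2\\&d\end{pmatrix}\right). \]
After conjugation by $\delta$, such a pair has Levi component $t=a$, $A=\left(\begin{smallmatrix}a&x_1+x_2\\&d\end{smallmatrix}\right)$. Inserting the Fourier expansion for $\pi$ gives the product over all places $v$ of
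\[ Z_v(s)=\int_{\Q_v^\times N_H(\Q_v)\backslash H(\Q_v)}W_{\Phi_s}(\delta g)\,W_1(g)\,W_2(g)\,dg , \]
where $W_i$ is the Whittaker function of $g_i$, and $W_{\Phi_s}$ is taken for the opposite additive character.

Let $v=\ell\notin S$, and let $g$ be diagonal, with root values of valuations $n_1,n_2$ in the two factors. Then $n_1\equiv n_2\bmod2$. In the Iwasawa decomposition of $\delta g$, the element $t^2/\det A$ has valuation $\max(n_1,n_2)$, and $A$ is diagonal with root value of valuation $\min(n_1,n_2)$. Write $\mathrm{ch}_n$ for the trace on $\Sym^n$ of a Satake parameter scaled to have determinant one. With compatible choices of square roots,
\[ Z_\ell(s)=\sum_{\substack{n_1,n_2\ge0\\ n_1\equiv n_2\ (2)}}\mathrm{ch}_{\min(n_1,n_2)}(\pi)\,\mathrm{ch}_{n_1}(\sigma_1)\,\mathrm{ch}_{n_2}(\sigma_2)\,\bigl(\eta(\ell)^{1/2}\ell^{-s-1/2}\bigr)^{\max(n_1,n_2)} . \]
This is the graded character of the $\mathrm O_4$-harmonic polynomials on $\C^2\otimes\C^4$. The polynomial ring is the tensor product of the harmonics with the invariants $\Sym(\Sym^2\C^2)$. Hence
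\[ Z_\ell(s)=\frac{L_\ell(E,\rho^\vee,s+1)}{L_\ell(\Sym^2\pi\otimes\eta,2s+1)} . \]
The function $L^S(\Sym^2\pi\otimes\eta,s)$ is finite and non-zero at $s=1$, as are the Euler factors of $L(E,\rho^\vee,s)$.

All the representations are tempered. The same Iwasawa decomposition therefore shows that every $Z_v(s)$ converges absolutely for $\operatorname{Re}s>-\frac12$. Put $Z_v=Z_v(0)$. At a finite place, take a section with small support in the open orbit. The integral becomes a Mellin transform of a product of three Kirillov functions, which can be made non-zero.

At infinity the integral reduces to one over positive diagonal $g$. The compact part of $\delta g$ is then a rotation in $\mathrm{SO}(2)\subset\mathrm U(2)$, through an angle $\vartheta$ which stays in one open quadrant. Restriction to $Y_H$ picks out the vector of weight $(-1,-1)$ in the type $(0,-2)$. Its matrix coefficient against the vector of weight $(0,-2)$ is a non-zero multiple of $\sin\vartheta\cos\vartheta$. The three Whittaker functions are positive powers of $y$ times $e^{-2\pi y}$, for $y>0$. So the integrand has constant phase, and $Z_\infty\ne0$.
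\end{proof}

\subsection{Test vectors at $p$}

The spin Satake parameters of $I_p$ are $p^{-1/2}(\alpha,\alpha\eta(p),\beta,\beta\eta(p))$. They are distinct and of complex absolute value one, so $I_p$ is an irreducible principal series. It can be induced from any Weyl conjugate of its inducing character. In each of these models, the $\Iw$-fixed function supported on $Bw_0N(\Z_p)$ is an eigenvector of $U_1$ and $U_2$. On $I_p\otimes|\nu|^{-1}$ its eigenvalues are $p^{1/2}x_1$ and $px_1x_2$, where $x_1,x_2$ are the first two parameters in the corresponding ordering. We let $\Phi_p$ be the eigenvector with
\[ U_1=\alpha,\qquad U_2=\alpha^2\eta(p). \]

\begin{lemma}\label{lem:test}
Let $g_{i,p}\in\sigma_{i,p}$ be non-zero Iwahori-fixed eigenvectors of $U'_p$. There is an adapted $\gamma\in G(\Q_p)$ with $Z_p(\gamma\Phi_p,g_{1,p},g_{2,p})\ne0$.
\end{lemma}

\begin{proof}
Realise $\sigma_{i,p}$ as a principal series in which $g_{i,p}$ is supported on the Borel subgroup times the Iwahori subgroup. By Frobenius reciprocity, $Z_p$ corresponds to a non-zero functional $z$ on $I_p$. It transforms under $B_H(\Q_p)$ by a character whose values are roots of unity times powers of $p^{1/2}$.

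Let $b\in B(\Q_p)$ and $\gamma=\diag(p,p,1,1)^nb$. For $n\gg0$ this is adapted, since $b$ fixes the standard flag up to scaling. Also for $n\gg0$, $Z_p(\gamma\Phi_p,g_{1,p},g_{2,p})$ is a non-zero multiple of $z(b\Phi_p)$. The vectors $b\Phi_p$ span the functions supported on the open Bruhat cell. So it suffices to show that no $B_H$-orbit outside that cell supports a distribution with the equivariance of $z$.

Consider a point outside the open cell: a vector $v$, up to scaling, in a Lagrangian $\Lambda$, with $v\perp e_1$ or $\Lambda\cap(\Q_pe_1+\Q_pe_2)\ne0$. We claim that it is fixed by an element of $B_H(\Q_p)$ with eigenvalues $p,1$ on each $V_i$.

Suppose that $\Lambda$ is the graph of an isomorphism $V_1\to V_2$, and use it to identify these planes. Then $e_1$, $e_2$ and $v$ define three lines in a plane, and by assumption two of them coincide. Take an element for which all three are eigenlines. Otherwise $\Lambda=\Lambda_1\oplus\Lambda_2$ with $\Lambda_i\subset V_i$. Take the element which is $p$ on $\Lambda_i$ and $1$ on a complement, choosing the complement to be $\Q_pe_i$ if $e_i\notin\Lambda_i$. This proves the claim. The same description shows that there are finitely many orbits.

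Evaluate the equivariance condition for a distribution on the orbit at this element. It says that one of the four Satake parameters is a root of unity times a power of $p^{1/2}$, which contradicts \eqref{eq:alpha}.
\end{proof}

For $\ell\in S$, $\ell\ne p$, fix $\Phi_\ell,g_{1,\ell},g_{2,\ell}$ with $Z_\ell\ne0$. Let $\sE=\sE_\Phi\in H^2(X_L,\omega)$ be the resulting class. It is an eigenvector for a character $\lambda:\mathbf T\to\cO$. We put $\m=\lambda^{-1}(\varpi\cO)$. The Hecke polynomials of $\lambda$ are those of the Galois representation
\[ r_1\oplus r_2,\qquad r_1=H^1(E)\otimes\eta,\quad r_2=H^1(E). \]

\section{Hida theory at the Eisenstein point}\label{sec:hida}

\subsection{Concentration in the middle degree}

We use the following case of the theorems of Hamann--Lee \cite{HL} and Yang--Zhu \cite{YZ}. Suppose that $p\ge5$, and that for some odd $\ell\notin S$ no ratio of two of the four roots of the Hecke polynomial modulo $\m$ is $1$ or $\ell$. Then, at any neat level maximal at $\ell$, the corresponding localisation of $H^i(\overline Y,\overline\F_p)$ vanishes for $i<3$, and that of $H^i_c(\overline Y,\overline\F_p)$ vanishes for $i>3$.

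Such an $\ell$ exists by Chebotarev's theorem. Take $\eta(\ell)\ne1$, and let $\Fr_\ell$ have eigenvalues $a,b\in\F_p^\times$ on $E[p]$ with $a/b\neq1,\eta(\ell)^{\pm1}$. For given $a/b$ there are $(p-1)/2\ge9$ choices of $\ell\equiv ab$, and at most eight ratios to avoid.

\begin{lemma}\label{lem:middle}
We have $H^i(\overline Y,\cC/\varpi)_\m=0$ for $i\ne3$.
\end{lemma}

\begin{proof}
The module $\cC/\varpi$ is a union of successive extensions of characters of $K_p$ of order prime to $p$, so the theorem just quoted applies to it. It remains to show that the cohomology of the Borel--Serre boundary vanishes at $\m$ in degrees $4$ and $5$.

On each boundary stratum the spherical operators act through the Satake map to the Levi subgroup; compare \cite[\S3]{NT16}. For the Siegel and Borel strata, the resulting Galois representations have a one-dimensional constituent. These strata do not contribute, since $E[p]$ is absolutely irreducible.

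A Klingen stratum is a bundle of three-dimensional nilmanifolds over an open modular curve. Its $H^5$ is zero. Its $H^4$ is the $H^1$ of the curve with coefficients in the coinvariants of $\cC/\varpi$ under a compact open subgroup $N_0$ of the unipotent radical. Let $w$ be the line stabilised by the parabolic. The points of $G/B$ with finite $N_0$-orbit are those with $v\in w$. A locally constant function supported elsewhere is a sum over orbits of size divisible by $p$, so it dies in the coinvariants. The coinvariants are thus functions on flags with $v\in w$.

On these flags, the central element $-1$ of the factor $\GL_2(\Z_p)$ of the Levi subgroup sends $u$ to $-u$. So it acts on the coefficients by $-1$. Every $\GL_2$-eigensystem which occurs therefore has weight two and odd nebentypus at $p$. The determinant of its Galois representation is, on inertia at $p$, an even power of the cyclotomic character. To contribute at $\m$, this representation would have to be a twist of $E[p]$, for which that power is odd.
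\end{proof}

\subsection{The Galois action}

Newton and Thorne \cite[Theorem B]{NT23} prove that $H^1_{\mathrm f}(k,\ad V_pE)=0$ for every totally real field $k$, where $\ad$ denotes the full adjoint. Since $\eta$ is even, this gives
\begin{equation}\label{eq:NT}
H^1_{\mathrm f}(\Q,\ad V_E)=H^1_{\mathrm f}(\Q,\ad V_E\otimes\eta^{-1})=0 .
\end{equation}
For these two representations $H^1_{\mathrm f}(\Q_\ell,-)=H^1(\Q_\ell,-)$ when $\ell\ne p$, by purity.

\begin{proposition}\label{prop:galois}
Let $M$ be the generalised $\lambda$-eigenspace in $H^3(\overline Y,\cC)_\m[1/p]$. The spherical operators act on $M$ by scalars, and $M$ is a direct sum of copies of $H^1(E)$ as a representation of $G_\Q$.
\end{proposition}

\begin{proof}
\emph{Step 1: the family.} Consider the weights $(k_1,k_2)=(2m-1,m-1)$ for $m\in(p-1)\Z$. They are interpolated by $\Lambda=\cO[[1+p\Z_p]]$, and $m=0$ gives $\cC$. Hida theory \cite{TU} provides a perfect complex of $\Lambda$-modules which specialises to the ordinary part of $R\Gamma(\overline Y,\cC_{k_1,k_2})$. For $m>0$ this is the ordinary cohomology of the algebraic local system of regular weight $(k_1,k_2)$. We call these points classical.

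By Lemma \ref{lem:middle}, the localisation of this complex at $\m$ is a free $\Lambda$-module $\mathbf H$ in degree $3$. Let $\hat\Lambda\cong L[[T]]$ be the completed local ring at $m=0$, and let $\hat{\mathbf H}$ be the $\lambda$-part of $\mathbf H\otimes\hat\Lambda$. Then $M=\hat{\mathbf H}/T$, and we may assume that this is non-zero.

In regular weight, cohomology is the direct sum of cuspidal and Eisenstein cohomology, and the latter injects into the cohomology of the boundary \cite{LS}. At $\m$ only cusp forms on the Levi subgroup of $Q$ contribute to the boundary. So the spherical operators act semisimply at classical points. Since these points are dense, they act semisimply on $\mathbf H\otimes\operatorname{Frac}\Lambda$.

Each classical eigensystem has a semisimple four-dimensional Galois representation whose irreducible constituents are pure. At $p$ it is upper triangular, with diagonal characters $\chi_1,\dots,\chi_4$ given by
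\[ 1,\quad\cyc^{-m},\quad\cyc^{-2m-1},\quad\cyc^{-3m-1} \]
times the unramified characters which send geometric Frobenius to
\[ U_1/\varepsilon,\quad U_2/(U_1\varepsilon),\quad U_1/U_2,\quad1/U_1 . \]
Here $\varepsilon$ is the value at $p$ of the unitary central character. For cusp forms see \cite{Wei,Urb,Mok}. For the boundary these facts follow from the case of $\GL_2$, by Kostant's theorem and weak admissibility. At $\lambda$ the four characters are distinct; $\chi_1,\chi_3$ are the constituents of $r_1$, and $\chi_2,\chi_4$ are those of $r_2$.

Take an irreducible component of the Hecke algebra of $\mathbf H$ through $\lambda$. Let $\mathbf I$ be its normalisation in a large enough finite extension of its fraction field. By interpolation of pseudocharacters we get a semisimple representation $\mathbf r$ over $\operatorname{Frac}\mathbf I$. The identity
\[ (\mathbf r(g_1)-\chi_1(g_1))\cdots(\mathbf r(g_4)-\chi_4(g_4))=0\qquad(g_i\in G_{\Q_p}) \]
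can be tested with the trace pairing, so it follows from the classical points. Hence $\mathbf r|_{G_{\Q_p}}$ has an increasing filtration $\Fil_i$ with graded pieces $\chi_i$.

\emph{Step 2: $\mathbf r$ is reducible.} Suppose not, and localise $\mathbf I$ at a prime above $\lambda$. By Ribet's lemma there is a stable lattice whose reduction is a non-split extension
\[ 0\to r_2\to\mathcal R\to r_1\to0 . \]
Consider the induced filtration on $\mathcal R$. The line $\Fil_1$ maps isomorphically to $\chi_1\subset r_1$, and $\mathcal R/\Fil_3$ is the quotient $\chi_4$ of $r_2$. So the local class of $\mathcal R$ is the image of the class of $\Fil_3/\Fil_1$ in $H^1(\Q_p,\chi_2\chi_3^{-1})$. The character $\chi_2\chi_3^{-1}$ is $\cyc$ times a non-trivial unramified character, so every such class is crystalline. Thus $\mathcal R$ gives a non-zero element of $H^1_{\mathrm f}(\Q,\ad V_E\otimes\eta^{-1})$, contrary to \eqref{eq:NT}.

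Therefore $\mathbf r=\mathbf r_1\oplus\mathbf r_2$, where $\mathbf r_i$ deforms $r_i$ and is locally an extension of $\chi_{i+2}$ by $\chi_i$.

\emph{Step 3: the $\mathbf r_i$ do not depend on the component.} Consider deformations of $r_i$ over $\hat\Lambda$-algebras which are unramified outside $S$ and have this local shape, with the prescribed $\Lambda$-valued characters on inertia. An element of the relative tangent space is crystalline at $p$, so this space is zero by \eqref{eq:NT}. The universal deformation ring is therefore a quotient of $\hat\Lambda$. It equals $\hat\Lambda$, because $\mathbf r_i$ exists. So the characteristic polynomial $P_{i,\ell}$ of geometric Frobenius on $\mathbf r_i$ has coefficients in $\hat\Lambda$ and is the same for all components. By semisimplicity, the spherical operators act on $\hat{\mathbf H}$ by elements of $\hat\Lambda$.

\emph{Step 4: only $\mathbf r_2$ occurs.} By the congruence relation, $(P_{1,\ell}P_{2,\ell})(\Fr_\ell^{-1})$ kills $\hat{\mathbf H}$. At a classical point, $\mathbf r_1$ is irreducible, since it is residually so. It is therefore pure, and its determinant shows that its weight is $2m+1$. By Deligne's theorem, $H^3(\overline Y,-)$ has weights at least $k_1+k_2+3=3m+1$ there. Hence $P_{1,\ell}(\Fr_\ell^{-1})$ has non-zero determinant on $\mathbf H\otimes_\Lambda\mathbf I$, and $P_{2,\ell}(\Fr_\ell^{-1})$ kills $\hat{\mathbf H}$.

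By Chebotarev's theorem, each $g\in G_\Q$ satisfies on $M$ its characteristic polynomial on $r_2$. As $r_2$ is absolutely irreducible of dimension two, $M$ is a sum of copies of $r_2$ by \cite[Theorem 1]{BLR}.
\end{proof}

\section{Proof of Theorem \ref{thmA}}\label{sec:recip}

\subsection{The support of the coherent class}

Let $s_{ij}=h(e_i\wedge e_j)$ and $\|s\|=\max|s_{ij}|$. These sections generate $\hat\omega$ and satisfy
\[ s_{23}=-s_{14},\qquad s_{14}^2=s_{12}s_{34}-s_{13}s_{24}. \]
Define open sets
\[ \Omega_j=\{|s_{1j}|\ge|p|\,\|s\|\}\quad(j=2,3),\qquad\Omega=\Omega_2\cup\Omega_3,\qquad W=\{|s_{12}|,|s_{13}|\le|p|\,\|s\|\}. \]
Until the end of \S\ref{sec:local} we work at a level $K^pK_p'$, where $K'_p$ is a deep principal congruence subgroup. These sets descend to that level, and $X=\Omega\cup W$.

We use the following facts from \cite[Theorem IV.1.1]{Sch15}. For $ij\in\{12,13,24,34\}$, consider the locus $|s_{ij}|=\|s\|$ in the minimal compactification $X^*$. It is affinoid at all deep enough levels, and functions of finite level are dense on it at infinite level. The same then holds for its $G(\Q_p)$-translates and their rational subsets. In particular it holds for $\Omega_3$.

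\begin{lemma}\label{lem:support}
The restriction of $\sE$ to $W$ is zero.
\end{lemma}

\begin{proof}
We may work over $\C_p$. On $W$ we have $\|s\|=\max(|s_{24}|,|s_{34}|)$, so $W$ is the preimage of a union $W^*$ of two affinoids in $X^*$. Let $D$ be the boundary divisor of $X$. The sheaf $\mathscr O(-D)$ has no higher direct images on $X^*$ \cite[\S8.2]{AIP}. Hence $H^2(W,\omega(-D))=0$, and it is enough to show that $\sE$ vanishes on $W\cap D$.

Let $D_0$ be the union of the irreducible components of $D$ contained in $W$. Any other component meets $W$ in a space which is empty, or is proper with one-dimensional fibres over an affinoid curve. Such a space has no coherent $H^2$. So it is enough to show that $\sE$ vanishes on $D_0$.

The dualising sheaf of $D$ is $\omega^3$. By duality we must show that $\langle\sE,\partial f\rangle=0$ for every $f\in H^0(D,\omega^2)$ which vanishes outside $D_0$. Here $\partial f\in H^1(X,\omega^2(-D))$, and the pairing is Serre duality on $X$. In the tower this pairing is $G(\A_f)$-invariant, up to a power of $|\nu|$.

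Restriction to the boundary curves of $X^*$ embeds $\varinjlim H^0(D,\omega^2)$ in a representation induced from $Q(\A_f)$. The inducing space consists of modular forms of weight two, and the centre of the Levi subgroup acts on it through algebraic Hecke characters. The value at $g\in G(\A_f)$ is the restriction to a curve along which the Tate module of the toric part spans the line of $g_p^{-1}e_1$. The map $\pi_{\mathrm{HT}}$ sends the cusps of this curve to a dense set of the $\Q_p$-rational Lagrangians containing that line. If the curve lies in $W^*$, all these Lagrangians contain $e_1$ modulo $p$. This forces $g_p\in Q(\Q_p)\Iw$.

Since $\sE$ is fixed by $\Iw$, we may average $f$ over $\Iw$. Then $f$ lies in the finite-dimensional space of $K^p\Iw$-fixed sections supported on $Q(\Q_p)\Iw\times G(\A_f^p)$. Let $t=\diag(p^2,p,p,1)$, which is central in the Levi subgroup. The operator $[\Iw t^{-1}\Iw]$ preserves this space, and acts on it as $t^{-1}$ acts on the inducing space. Its eigenvalues are thus roots of unity times powers of $p$. Its transpose acts on $\sE$ by a power of $p$ times $\alpha^2\eta(p)$. By \eqref{eq:alpha}, the pairing is zero.
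\end{proof}

\subsection{A logarithmic class}

Write $[v]$ for the coefficient of $e_1$ in a vector, and $[u]$ for the coefficient of $e_1\wedge e_2$ in a bivector. For $k\in K_p'$ put
\[ a(k)=\log\frac{[k^{-1}v]}{[v]},\qquad b(k)=\log\frac{[k^{-1}u]}{[u]},\qquad z(k)=b(k)-2a(k)+\log\nu(k). \]
These are cocycles with values in the continuous functions on $\mathfrak B$ of degree $0$ in $v$ and $u$. They define classes on $X$.

\begin{proposition}\label{prop:xi}
There is a class $\xi\in H^1(\Omega,\cC\hot\hat\omega^{-1})$ such that $h(u)\,\xi=z$ in the cohomology of each of $\Omega_2$ and $\Omega_3$.
\end{proposition}

\begin{proof}
On $\Omega_2\times\mathfrak B$ we have $h(u)/([u]s_{12})\equiv1\bmod p$. So $\xi_2=z/h(u)$ is a cocycle with the required coefficients.

On $\Omega_3$ the function $h(u)$ has zeros, and we first change $z$ by a coboundary. Define $v^\sharp\in V\otimes\hat\omega$ by
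\[ \langle v^\sharp,w\rangle=h(v\wedge w)\qquad(w\in V). \]
It is orthogonal to $v$ and lies in $\ker h$. So $m=v\wedge v^\sharp$ lies in $(v\wedge v^\perp)\otimes\hat\omega$, and $h(m)=0$. Put $f=[m]/[v]^2$. Since $e_1^\sharp=s_{14}e_1+s_{13}e_2-s_{12}e_3$, we have $f/s_{13}\equiv1\bmod p$ on $\Omega_3\times\mathfrak B$. As $k$ multiplies the symplectic form by $\nu(k)$,
\[ \frac{kf}{f}=\nu(k)\,\frac{[k^{-1}m]}{[m]}\left(\frac{[k^{-1}v]}{[v]}\right)^{-2}. \]
Therefore
\[ z'(k):=z(k)-\log\frac{kf}f=\log\frac{[k^{-1}u]}{[u]}-\log\frac{[k^{-1}m]}{[m]} . \]

We claim that $z'$ is divisible by $h(u)$. Normalise $[u]=1$ and put $m_0=m/[m]$. Let $n\in v\wedge v^\perp$ be the element with $[n]=0$ in which $e_1\wedge e_3$ has coefficient $1$. Then $n\equiv e_1\wedge e_3\bmod p^2$, and $h(n)/s_{13}\equiv1\bmod p$. We have
\[ u=m_0+\tau n,\qquad\tau=h(u)/h(n),\qquad|\tau|\le|p|^{-1}, \]
and hence
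\[ z'(k)=\log\left(1+\tau\,\frac{[k^{-1}n]}{[k^{-1}m_0]}\right). \]
Here $[k^{-1}n]\equiv0\bmod p^2$ and $[k^{-1}m_0]\equiv1\bmod p$. So the series converges and is divisible by $\tau$, which proves the claim. Put $\xi_3=z'/h(u)$. It is a cocycle: the formulas are analytic in the flag and in the $s_{ij}$, and $h(u)$ is not a zero divisor among such analytic functions.

After shrinking $K'_p$, there is a $K_p'$-invariant section $s$ of $\omega$ on $\Omega_3$ with $s/s_{13}\equiv1\bmod p$. Then $z-z'$ is the coboundary of $\log(f/s)$. On $\Omega_2\cap\Omega_3$, the difference $\xi_2-\xi_3$ is thus the coboundary of $\log(f/s)/h(u)$. The Mayer--Vietoris sequence gives $\xi$.
\end{proof}

The class $\xi$ depends on choices, and we shall not need it to be Hecke-equivariant.

\subsection{The local reciprocity law}\label{sec:local}

\begin{proposition}\label{prop:local}
There is a class $\Xi\in H^3(Y_L,\cC\hot\C_p)$ of level $K$ such that
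\begin{equation}\label{eq:local}
[\Xi;\gamma,\mu_1(w_1),\mu_2(w_2)]=\cP(\gamma\sE,g_1,g_2)\,y_1(w_1)\,y_2(w_2)\,\log\cyc
\end{equation}
in $H^1(L,\C_p)$, for all adapted $\gamma$, all weight one data $(\mu_i,g_i,y_i)$ and all $w_i\in\rho_i$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:support}, $\sE$ lifts to a class $\sE_c$ with support in the closed set $X\setminus W\subset\Omega$. So $\xi\cup\sE_c$ extends by zero to a class
\[ \Xi\in H^3(X_L,\cC\hot\Oh)\cong H^3(Y_L,\cC\hot\C_p). \]
The isomorphism comes from the primitive comparison theorem \cite[Theorem 6.2.1]{DLLZ}, applied to the finite submodules of the $\cC/\varpi^n$. It suffices to prove \eqref{eq:local} for this class, up to a fixed non-zero constant. Indeed, $\sE$ and the set of adapted elements are invariant under $K_p$, so we can then average $\Xi$ over $K_p/K_p'$ and rescale.

Choose a smooth compactification $Z$ of $Y_H(J)$ with normal crossings boundary, which maps to $X_1\times X_1$ and, by $\iota$ followed by $\gamma$, to $X$. Let $Z_\Omega$ be the preimage of $\Omega$. The product
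\[ \theta=\xi\cup\mu_1(w_1)\cup\mu_2(w_2)\in H^3(Z_\Omega,\hat\omega^{-1}(2)) \]
comes from a sheaf extended by zero across the boundary. Such sheaves have the same Kummer-\'etale and \'etale cohomology, so we may regard $\theta$ as a class on the usual pro-\'etale site.

By \cite[Proposition 6.16]{Sch13}, the direct images of $\Oh(2)$ on the \'etale site of $Z$ are $\Omega^2_Z$ in degree $2$ and $\Omega^2_Z\cdot\log\cyc$ in degree $3$. The others vanish. So the edge map sends $\theta$ to $\theta_0\log\cyc$, for some $\theta_0\in H^0(Z_\Omega,\Omega^2_Z\otimes\omega^{-1})$. Moreover
\[ H^5(Z,\Oh(2))=H^2(Z,\Omega_Z^2)\cdot\log\cyc , \]
and under this identification the \'etale trace is a universal non-zero multiple of the Serre trace. Up to that constant, the left side of \eqref{eq:local} is therefore $\vol(J)\tr(\sE_c\cup\theta_0)\log\cyc$. It remains to show that, for a universal sign,
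\begin{equation}\label{eq:theta}
\theta_0=\pm\,y_1(w_1)\,y_2(w_2)\,(g_1\cup g_2)|_{Z_\Omega}.
\end{equation}
The right side of \eqref{eq:theta} extends to $Z$, so we may then replace $\sE_c$ by $\sE$.

Let $Z'\subset Z_\Omega$ be the part lying over $\cU_1\times\cU_2$. There $h(v_1)$ and $h(v_1\wedge v_2)=h(v_1)h(v_2)$ are invertible for all $v_i\in\mathfrak b_i$. So on the flags which enter the pairing, the sections $h(v)/[v]$ and $h(u)/[u]$ generate line bundles. The group multiplies them by $\exp(-a)$ and $\exp(-b)$, which are congruent to $1$ modulo $p$. Since $\Oh^+/p=\mathscr O^+/p$, each of these sections is, \'etale locally on $Z'$, congruent modulo $1+p\Oh^+$ to a section of finite level which is locally constant in the flag. Taking logarithms of the ratios shows that $a$ and $b$ are \'etale locally coboundaries.

Hence, \'etale locally on $Z'$,
\[ \xi=\frac{\log\nu}{h(v_1)h(v_2)} . \]
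By the Weil pairing, the class of $\log\nu$ is $\pm\log\cyc$. Thus $\theta_0=\pm\ES(\mu_1(w_1))\cup\ES(\mu_2(w_2))$ on $Z'$. By Lemma \ref{lem:ohta}, this proves \eqref{eq:theta} on $Z'$.

Finally we check that $Z'$ meets every connected component of $Z_\Omega$, so that \eqref{eq:theta} follows by analytic continuation. On $\Omega$ we have $h(v)\ne0$ for all flags in $\mathfrak B$, so $Z_\Omega$ lies over $\cU_1\times X_1$. Fix a non-cuspidal classical point in the first factor, and let $\Gamma$ be a connected component of the corresponding fibre of $Z_\Omega$. It is open in a modular curve. Off $\cU_2$ the period map takes values in a profinite set of rational lines, on which the inequalities defining $\Omega$ are closed conditions. If $\Gamma$ missed $\cU_2$, it would therefore also be closed. It would then be a whole component of the curve with no supersingular point, which is impossible.
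\end{proof}

\subsection{Proof of the theorem}

\begin{theorem}\label{thm:recip}
There is a class $\bx\in H^3(Y_{\Z[1/S]},\cC\otimes V_E)$, on which the spherical operators act through $\lambda$, such that for all adapted $\gamma\in\prod_{\ell\in S}G(\Q_\ell)$ and all weight one data,
\[ \exp^*[\bx;\gamma,\mu_1,\mu_2]=\cP(\gamma\sE,g_1,g_2)\cdot y_1\otimes y_2 . \]
\end{theorem}

\begin{proof}
Let $t\in\mathbf T$. Expanding $t$ into cosets and applying \eqref{eq:local} to each term shows that the periods of $t\Xi$ are $\lambda(t)$ times those of $\Xi$.

Clear denominators in $\Xi$. Its image in $H^3(Y_L,\cC\otimes\cO_{\C_p}/\varpi^n)$ generates a finite $\mathbf T$-module, because the coefficient sheaf is a union of finite sheaves preserved by the Hecke operators. Let $\Xi_{\m}$ be the compatible system of $\m$-components of these images. For each $n$ there is $t_n\equiv1\bmod\m^n$ with $t_n\Xi\equiv\Xi_\m\bmod\varpi^n$. Now $\lambda(t_n)\to1$, and $H^1(L,\cO_{\C_p})$ is a lattice modulo bounded torsion, by Tate's theorem. So $\Xi_\m$ has the same periods as $\Xi$.

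By Lemma \ref{lem:middle} and the Hochschild--Serre spectral sequence, $\Xi_\m$ lies in $(H^3(\overline Y,\cC)_\m\otimes\C_p)^{G_L}$. This space is finite-dimensional, so the projection to its generalised $\lambda$-eigenspace is given by some $t\in\mathbf T[1/p]$ with $\lambda(t)=1$. Hence \eqref{eq:local} holds for a class in $(M\otimes_L\C_p)^{G_L}$.

By Proposition \ref{prop:galois}, the map
\[ \mathrm{ht}:(M\otimes V_E)^{G_\Q}\longrightarrow(M\otimes_L\C_p)^{G_L} \]
is an isomorphism. By Lemma \ref{lem:middle} again, its source is the $\lambda$-part of $H^3(Y_{\Z[1/S]},\cC\otimes V_E)$. Let $\bx$ be the preimage of our class.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
For each of the four pairs of eigenvalues of $\rho_1(\Fr_p)$ and $\rho_2(\Fr_p)$, take the weight one data with the local components $g_{i,\ell}$ fixed in \S\ref{sec:coh}. Choose $\gamma$ by Lemma \ref{lem:test}. By Theorem \ref{thm:recip} and Proposition \ref{prop:period}, $\exp^*[\bx;\gamma,\mu_1,\mu_2]$ is $L(E,\rho^\vee,1)$ times a non-zero multiple of $y_1\otimes y_2$. These four tensors form a basis of $\rho^\vee$.
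\end{proof}

\section{Arithmetic applications: vanishing of Selmer groups}\label{sec:selmer}

\subsection{Derived Hecke classes}

Let $T\subset V_E\otimes\rho_1^\vee\otimes\rho_2^\vee$ be a tensor product of stable lattices, and let $T^*=\Hom(T,\cO(1))$. Let $c\in H^1(\Z[1/S],T)$ be an integral multiple of one of the classes $[\bx;\gamma,\mu_1,\mu_2]$, obtained by clearing all denominators and omitting the volume factor. The integral classes $\bx$ and $\mu_i$ are still exact eigenvectors, since they lie in torsion-free modules.

Fix a complex conjugation. Let $\epsilon$ be the involution of $T$ given by its action on the factor $\rho_1^\vee$ alone. We call $\tau\in G_\Q$ \emph{suitable} if it acts on $F$ as this complex conjugation, and on $T_pE$ with eigenvalues $u,u^{-1}\in\Z_p^\times$ satisfying $u^4\neq1$. Every such $u$ occurs, since $p$ is admissible. A suitable element fixes $\mu_{p^\infty}$.

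For $\ell\equiv1\bmod p^n$, fix a surjection $\log_\ell:\F_\ell^\times\to\Z/p^n$. We also regard it as a character of $\Gal(\Q(\mu_\ell)/\Q)$.

\begin{proposition}\label{prop:derived}
Let $\tau$ be suitable. There is an integer $e$ with the following property. For every $n$, and every $\ell\notin S$ with $\Fr_\ell$ sufficiently close to $\tau$, there is a class $\kappa\in H^2(\Z[1/S\ell],T/p^n)$ such that
\begin{enumerate}
\item the restriction of $\kappa$ to $\Q_\ell$ is a unit multiple of $\log_\ell\cup\,\epsilon c$;
\item $p^e\kappa=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $\ell\equiv1\bmod p^n$. The character $\varphi\left(\begin{smallmatrix}a&*\\ *&d\end{smallmatrix}\right)=\log_\ell(a/d)$ of the Iwahori subgroup of $\GL(V_1)$ at $\ell$ defines a class $[\varphi]\in H^1(-,\Z/p^n)$ on the modular curve with additional level $\Gamma_0(\ell)$. Let $\mu_1'$ be the trace of $[\varphi]\cup\diag(1,\ell)\mu_1$ to level prime to $\ell$. It has cohomological degree two. Define
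\[ \kappa=\tr\bigl(\iota^*(\gamma\bx)\cup\mu_1'\cup\mu_2\bigr). \]

(1) We compute the residue of $\mu_1'$ along the fibre at $\ell$. It lies in the $H^1_c$ of that fibre, so it is determined by its restriction to the ordinary locus. Over this locus the curve of level $\Gamma_0(\ell)$ has two parts, where the subgroup of order $\ell$ is multiplicative or \'etale. On them $[\varphi]$ is $\pm\log_\ell$ plus an unramified class, with opposite signs. So the residue is the difference of the two terms of the Eichler--Shimura relation, applied to $\mu_1$.

The sum of these terms is zero, because $\rho_1(\Fr_\ell)$ has trace zero. One of them is Frobenius up to a diamond operator, and Frobenius acts on the Galois-invariant class $\mu_1$ as a unit times $\epsilon$. Hence, for some unit $b$, the class $\mu_1'-b\log_\ell\cup\,\epsilon\mu_1$ has zero residue and extends over $\Z_\ell$. The other factors and the trace also extend over $\Z_\ell$. Since $H^2(\Z_\ell,T/p^n)=0$, this proves (1).

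(2) Let $\Delta$ be the Sylow $p$-subgroup of the diagonal torus of $H(\Z_\ell)$, and let $\Delta_0$ be its subgroup of scalars. Then $\varphi$ is a character of $\Delta/\Delta_0$. Consider triples of lattices
\[ \mathbf a=(a_0,a_1,a_2)\in G(\Q_\ell)/G(\Z_\ell)\times(\GL_2(\Q_\ell)/\GL_2(\Z_\ell))^2 . \]
If $\Delta_0\subset\Delta'\subset\Delta$ and $\Delta'$ fixes $\mathbf a$, put
\[ \kappa_{\Delta'}(\mathbf a)=\tr\bigl([\varphi]\cup\iota^*(a_0\gamma\bx)\cup a_1\mu_1\cup a_2\mu_2\bigr)\in H^2(\Z[1/S\ell],T/p^n). \]
The trace is taken at the level whose $\ell$-component is $\Delta'$ times a deep principal congruence subgroup. As $\ell\equiv1\bmod p^n$, the depth does not matter, and $\kappa_{\Delta'}$ is invariant under simultaneous translation by the diagonal torus. Clearly $\kappa_{\Delta_0}=0$. Also $\kappa_\Delta(1,\diag(1,\ell),1)$ is a unit multiple of $\kappa$, since the two levels differ by an index prime to $p$.

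Let $t$ be a spherical operator for one of the three factors, with eigenvalue $\lambda_t$ and matrix $t(\mathbf a,\mathbf a')$. Grouping the terms of $t$ into $\Delta'$-orbits and using the projection formula gives
\begin{equation}\label{eq:mackey}
\lambda_t\,\kappa_{\Delta'}(\mathbf a)=\sum_{\mathbf a'\bmod\Delta'}t(\mathbf a,\mathbf a')\,\kappa_{\operatorname{Stab}_{\Delta'}(\mathbf a')}(\mathbf a').
\end{equation}
A lattice fixed by a subgroup of $\Delta$ splits along the eigenspaces of that subgroup. So the stabilisers in $\Delta$ which occur are $\Delta$, the kernels of the roots of $G$, and $\Delta_0$.

Fix such a stabiliser $\Delta'\neq\Delta_0$, and work modulo the span of the values of $\kappa_{\Delta''}$ for the smaller stabilisers $\Delta''$. Then only the $\Delta'$-fixed triples remain in \eqref{eq:mackey}. These are the lattices coming from the three Levi subgroups which centralise $\Delta'$. Modulo $p^n$, restricting Hecke correspondences to these lattices is the Satake map to the Levi subgroups. Indeed, $\ell\equiv1$, and the non-trivial orbits in the sum defining the constant term have size divisible by $p^n$; compare \cite[\S3]{Ven}.

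Choose an element $s$ which is central in all three Levi subgroups and is Weyl-conjugate in $G$ to $\diag(\ell,\ell,1,1)$ or $\diag(\ell,1,1,\ell^{-1})$. Let $x_i$ be the operator translating $a_i$ by $s$. On $\kappa_{\Delta'}$ we have $x_0x_1x_2=1$. Moreover $x_i$ satisfies the monic polynomial whose roots are the values of the $i$-th Satake parameter on the Weyl orbit of $s$. So $\kappa_{\Delta'}$ is killed by the resultant $\prod(\zeta_0\zeta_1\zeta_2-1)$, where $\zeta_i$ runs over these roots.

As $\Fr_\ell\to\tau$, the products $\zeta_0\zeta_1\zeta_2$ tend to $\pm u^{\pm1}$ for the first type of $s$, and to $-1$ or $-u^{\pm2}$ for the second. None of these is $1$. So the resultants divide a power $p^{e_0}$ which depends only on $\tau$. Applying this first to $\Delta$ and then to the kernels of the roots gives $p^{2e_0}\kappa_\Delta=0$.
\end{proof}

\subsection{An integrality relation}

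Here $H^1_c$ denotes compactly supported Galois cohomology. We fix a basis of $\cO(1)$, and use the same letter for a class and for a cocycle representing its image in $H^1$.

\begin{proposition}\label{prop:integral}
For every $s\in H^1_c(\Z[1/S],T^*)$ and every suitable $\tau$,
\[ \bigl\langle(\tau-1)^{-1}s(\tau),\ \epsilon\,c(\tau)\bigr\rangle\in\cO . \]
\end{proposition}

\begin{proof}
Put $d=\det(\tau-1\mid T^*)$, which is non-zero. Choose $n$ with $p^ed\mid p^n$, and take $\ell$ and $\kappa$ as in Proposition \ref{prop:derived}. If $\Fr_\ell$ is close to $\tau$, then $d$ kills $H^1(\F_\ell,T^*)$. So $ds$ lifts to a class $\tilde s\in H^1_c(\Z[1/S\ell],T^*)$. The Poitou--Tate pairing $\langle\tilde s,\kappa\rangle\in\cO/p^n$ is killed by $p^e$, so it is divisible by $d$.

On the other hand, the reduction of $\tilde s$ modulo $d$ is, up to sign, the boundary of the local class
\[ y=d\,(\Fr_\ell-1)^{-1}s(\Fr_\ell)\in H^0(\Q_\ell,T^*/d). \]
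Modulo $d$, the pairing is therefore the local invariant of $\pm y\cup\kappa$ at $\ell$. By Proposition \ref{prop:derived}(1), this is a unit multiple of $\langle y,\epsilon c(\Fr_\ell)\rangle$. This proves the assertion with $\Fr_\ell$ in place of $\tau$. Now let $\Fr_\ell$ tend to $\tau$, using Chebotarev's theorem.
\end{proof}

The conclusion is linear in $c$, so it also holds for $\cO$-linear combinations of our classes.

\subsection{Proofs of Theorem \ref{thmB} and Corollary \ref{corC}}

\begin{proof}[Proof of Theorem \ref{thmB}]
The values $L(E,\rho,1)$ and $L(E,\rho^\vee,1)$ are complex conjugates, so both are non-zero. By symmetry it suffices to treat $V_E\otimes\rho=T^*[1/p]$. Put $\mathcal V=T[1/p]$.

Suppose that $0\ne s\in H^1_{\mathrm f}(\Q,V_E\otimes\rho)$. The local $H^1$ vanishes at every place other than $p$. By Theorem \ref{thmA}, our classes span $H^1(\Q_p,\mathcal V)/H^1_{\mathrm f}$. Global reciprocity and local duality then show that $s$ is zero at $p$ too. After scaling, $s$ comes from $H^1_c(\Z[1/S],T^*)$.

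The representation $\mathcal V$ is semisimple, with irreducible constituents $V_E\otimes\rho'$ for $\rho'\subset\rho^\vee$. The multiplicity of $\rho'$ in $\rho^\vee$ is at most $\dim\rho'$. For characters this is Schur's lemma, and otherwise it follows from $\dim\rho=4$. The vectors $\exp^*c$ span $\rho^\vee$. So we can choose a linear combination $c$ of our classes such that $\exp^*\phi(c)\ne0$ for every non-zero $G_\Q$-map $\phi$ from $\mathcal V$ to an irreducible representation.

Let $\mathcal G$ be the absolute Galois group of $F(E[p^\infty])$. The group $G_\Q/\mathcal G$ has a central element acting as $-1$ on all the representations in question, so restriction to $\mathcal G$ is injective on $H^1$. Let $\mathcal V_s\ne0$ be the $L$-span of $s(\mathcal G)$. It has the form $V_E\otimes\rho_s$ with $\rho_s\subset\rho$.

We claim that $(s,c)(\mathcal G)$ spans $\mathcal V_s\oplus\mathcal V$. Otherwise there are $G_\Q$-maps $\phi',\phi$ to an irreducible representation, not both zero, with $\phi'(s)+\phi(c)=0$ in $H^1$. Localising at $p$ gives $\phi=0$. Then $\phi'=0$ by the definition of $\mathcal V_s$. This proves the claim.

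Choose an eigenvalue $u_0=\pm1$ of complex conjugation on $\rho_s$. Let $\tau$ be a suitable element acting on $T_pE$ as $\diag(u,u^{-1})$ in a fixed basis. For $g\in\mathcal G$ the element $g\tau$ is suitable, and $s(g\tau)=s(g)+s(\tau)$; likewise for $c$. Apply Proposition \ref{prop:integral} to $\tau$, $g\tau$, $g'\tau$ and $gg'\tau$, and take the alternating sum. This gives
\[ \bigl\langle(\tau-1)^{-1}s(g),\epsilon c(g')\bigr\rangle+\bigl\langle(\tau-1)^{-1}s(g'),\epsilon c(g)\bigr\rangle\in\cO\qquad(g,g'\in\mathcal G). \]
Multiply by $u-u_0$ and let $u\to u_0$. The operator $(u-u_0)(\tau-1)^{-1}$ tends to an endomorphism $A$ of $\mathcal V_s$, and $A\neq0$ by the choice of $u_0$. We obtain
\[ \langle As(g),\epsilon c(g')\rangle+\langle As(g'),\epsilon c(g)\rangle=0 . \]
This relation is bilinear, so by the claim it holds on all of $\mathcal V_s\oplus\mathcal V$. Applying it to $(x,0)$ and $(0,x')$ gives $\langle Ax,\epsilon x'\rangle=0$ for all $x\in\mathcal V_s$ and $x'\in\mathcal V$. Since $\epsilon$ is invertible, $A=0$, a contradiction.

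So the Selmer group vanishes. The statements on the Mordell--Weil and Tate--Shafarevich groups follow from the descent sequence for $E/F$ and the existence of admissible primes.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
By Tate's theorem, projective representations of $G_\Q$ lift to Artin representations. The lifts used below are odd, because complex conjugation acts non-trivially on the Galois closure of $k$.

In the quartic case, lift $A_4\subset\mathrm{PGL}_2(\C)$ to $\rho_1$. The permutation representation of $k$ is $\rho_1\otimes\rho_1^\vee$. Apply Theorem \ref{thmB} to $\rho_1$ and $\rho_1^\vee\otimes\chi$, whose determinants have product $\chi^2\ne1$.

In the quintic case the permutation representation is $1\oplus(\rho_1\otimes\rho_2)$, where $\rho_1,\rho_2$ are suitable lifts of the two embeddings $A_5\to\mathrm{PGL}_2(\C)$. The four-dimensional summand is self-dual and has no self-twist, so $\det\rho_1\det\rho_2=1$. We have
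\[ L(E/k,\chi,s)=L(E,\chi,s)\,L(E,\rho_1\otimes\rho_2\otimes\chi,s), \]
and both factors are holomorphic at $s=1$, hence non-zero there. Kato's theorem \cite[Corollary 14.3]{Kato04} applies to the first factor, and Theorem \ref{thmB} to the second.
\end{proof}

\end{document}
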